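\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\stab}{\operatorname{Stab}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\s}{\mathfrak{S}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\bG}{\overline{G}}
\newcommand{\bd}{\bar d}
\newcommand{\gp}[3]{({#1}\mid{#2})_{#3}}

\title[The canonical peripheral structure of an HHG]{The canonical peripheral structure\\ of a hierarchically hyperbolic group}
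\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every hierarchically hyperbolic group is hyperbolic relative to a canonical collection of subgroups that are not themselves relatively hyperbolic. This settles, for these groups, an accessibility question of Behrstock, Dru\c{t}u, and Mosher. The corresponding Bowditch boundary is the largest Hausdorff quotient of the HHS boundary in which every simplex is collapsed. In particular, the group is relatively hyperbolic if and only if its boundary carries a non-constant continuous function that is constant on simplices. The proof uses entropy to produce quasiconvex subgroups. It also shows that every infinite, finitely generated subgroup of a hyperbolic group lies in a smallest almost malnormal quasiconvex subgroup.
\end{abstract}

\maketitle

\section{Introduction}

A relatively hyperbolic structure confines the non-hyperbolic geometry of a group to its peripheral subgroups. If one of these subgroups is itself relatively hyperbolic, the structure can be refined. One would like to arrive at peripheral subgroups that are \emph{NRH}, meaning infinite and not hyperbolic relative to any collection of proper subgroups. Such a structure is unique and is preserved by quasi-isometries \cite{BDM}, much like the decomposition of an accessible group into one-ended pieces. However, it need not exist. Behrstock, Dru\c{t}u, and Mosher showed that Dunwoody's inaccessible group has none, and they asked whether this can happen for finitely presented groups \cite[Question 1.5]{BDM}; see also \cite{MOY}.

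This paper treats the question for \emph{hierarchically hyperbolic groups} (HHGs) \cite{BHS1,BHS2}, a class containing mapping class groups and the fundamental groups of all compact special cube complexes. Positive answers were known for families in which the peripheral subgroups can be listed explicitly. These include CAT(0) groups with isolated flats \cite{HK} and, by work of Behrstock, Hagen, Sisto, and Caprace, Coxeter groups \cite{BHSC}. Our first result covers all HHGs.

\begin{thm}\label{thm:canonical}
Every infinite hierarchically hyperbolic group $G$ is hyperbolic relative to a finite collection $\mc{Q}_G$ of NRH subgroups. This collection is unique up to conjugating its members. Whenever $G$ is hyperbolic relative to a collection $\mc{P}$, each member of $\mc{Q}_G$ is conjugate into a member of $\mc{P}$.
\end{thm}

Here $\mc{Q}_G=\emptyset$ when $G$ is hyperbolic, and $\mc{Q}_G=\{G\}$ when $G$ is NRH. In the second case the Bowditch boundary $\partial_B(G,\mc{Q}_G)$ is a point.

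The collection $\mc{Q}_G$ can be read from the boundary $\partial(G,\s)$ of Durham, Hagen, and Sisto \cite{DHS}, a compact space that also carries the structure of a simplicial complex. Abbott, Behrstock, and Russell \cite{ABR2} proved that each Bowditch boundary of $G$ is a quotient of $\partial(G,\s)$ in which every simplex is collapsed. We show that the largest Hausdorff quotient with this property is again a Bowditch boundary.

\begin{thm}\label{thm:boundary}
Let $(G,\s)$ be an infinite hierarchically hyperbolic group. A continuous map from $\partial(G,\s)$ to a Hausdorff space is constant on every simplex if and only if it factors through the quotient map $\partial(G,\s)\to\partial_B(G,\mc{Q}_G)$.
\end{thm}

\begin{cor}\label{cor:criterion}
An infinite hierarchically hyperbolic group $(G,\s)$ is hyperbolic relative to a collection of proper subgroups if and only if some non-constant continuous function $\partial(G,\s)\to\mathbb{R}$ is constant on every simplex.
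\end{cor}

The closest earlier criteria are those of Behrstock and Hagen for cubical groups \cite{BH}, of Russell \cite{Russell}, and of Abbott, Behrstock, and Russell \cite[Theorem 1.1]{ABR2}. Each of them tests a given candidate for the peripheral structure. In \cite{ABR2}, for instance, one must supply hierarchically quasiconvex subgroups whose limit sets are suitably arranged. Corollary \ref{cor:criterion} assumes no subgroups, no quasiconvexity, and no invariance of the function.

Theorem \ref{thm:canonical} also makes the rigidity results of \cite{BDM} available for every HHG.

\begin{cor}\label{cor:qi}
Every finitely generated group quasi-isometric to an infinite HHG is hyperbolic relative to a collection of NRH subgroups. A quasi-isometry between infinite HHGs induces a homeomorphism between the quotients in Theorem \ref{thm:boundary}.
\end{cor}

The first statement applies, for example, to all infinite virtually compact special groups.

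Theorems \ref{thm:canonical} and \ref{thm:boundary} both come from the following result, which does not mention hierarchical hyperbolicity. Roughly, a compactification is \emph{visible} if geodesics of $X$ that avoid a large finite set are small in it; see Definition \ref{defn:visible}.

\begin{thm}\label{thm:main}
Let $G$ be an infinite group with a finite symmetric generating set $A$ and a bound on the orders of its finite subgroups. Let $\mc{H}$ be a finite collection of infinite subgroups. Suppose that the Cayley graph $X$ of $G$ with respect to $A\cup\bigcup_{H\in\mc{H}}H$ is hyperbolic and that $G$ acts on it acylindrically. Then for every visible compactification $\bG$, the group $G$ is hyperbolic relative to a finite collection $\mc{Q}$ of subgroups, each having exactly one limit point in $\bG$.

Moreover, for each $H\in\mc{H}$, some conjugate of a member of $\mc{Q}$ contains both $H$ and every element of $A$ that fixes the limit point of $H$.
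\end{thm}

This has content even for hyperbolic groups. The next statement extends the existence of finitely generated malnormal closures in free groups \cite[Theorem 13.6]{KM}.

\begin{cor}\label{cor:malnormal}
Every infinite, finitely generated subgroup of a hyperbolic group is contained in a smallest almost malnormal quasiconvex subgroup.
\end{cor}

The difficulty in Theorem \ref{thm:main} is quasiconvexity. We gather the cosets of members of $\mc{H}$ that share a limit point into \emph{clusters}, defined so that their convex hulls branch at a uniform rate. If a hull strayed arbitrarily far from its cluster, it would produce arbitrarily large finite graphs with uniformly non-amenable covers. Random walks on these graphs converge to a stationary process whose current state is determined by its past and also by its future. An entropy estimate shows that this is incompatible with non-amenability. The argument is not effective, and it does not address whether the members of $\mc{Q}_G$ are thick.

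\subsection{Organization of the paper}
Section \ref{sec:background} states the results we use from the literature. Section \ref{sec:visible} develops visible compactifications, and Section \ref{sec:entropy} contains the entropy argument. We prove Theorem \ref{thm:main} and Corollary \ref{cor:malnormal} in Section \ref{sec:clusters}. The results on HHGs are deduced in Section \ref{sec:hhg}.

\section{Background on relative and hierarchical hyperbolicity}\label{sec:background}

\subsection{Coarse geometry}
We write $\gp{x}{y}{o}=\frac12(d(o,x)+d(o,y)-d(x,y))$. In a hyperbolic graph, we choose $\delta\geq1$ so that geodesic triangles are $\delta$--thin and
\[
\gp{x}{z}{o}\geq\min\{\gp{x}{y}{o},\gp{y}{z}{o}\}-\delta,
\qquad |d(o,[x,y])-\gp{x}{y}{o}|\leq\delta .
\]
We use acylindricity only through the following immediate consequence of its definition.
\begin{itemize}
\item[(Ac)] For each $r$ there is $R(r)$ such that, whenever $d(p,q)\geq R(r)$ and $p',q'$ are any two points, only finitely many $g$ satisfy $d(gp,p')\leq r$ and $d(gq,q')\leq r$.
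\end{itemize}
For elements of a group, $g_n\to\infty$ means that $g_n$ eventually leaves every finite set. The word metric for a finite generating set is denoted $d_G$.

\subsection{Relative hyperbolicity}
A graph is \emph{fine} if each edge lies in finitely many circuits of each length. A finitely generated group $G$ is \emph{hyperbolic relative to} $\mc{P}$ if it acts on a connected, fine, hyperbolic graph with finite edge stabilizers and finitely many orbits of edges, and $\mc{P}$ represents the conjugacy classes of infinite vertex stabilizers \cite{Bowditch}. We then call $\mc{P}$ a \emph{peripheral structure}. We need the following facts; see \cite{Bowditch,DS,Hruska} for the first.

\begin{itemize}
\item[(R1)] The members of $\mc{P}$ are finitely generated and undistorted, and they form an almost malnormal collection. A subgroup with exactly one limit point in the compactification $G\cup\partial_B(G,\mc{P})$ is conjugate into a member of $\mc{P}$.
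\item[(R2)] Replacing a member of $\mc{P}$ by one of its own peripheral structures gives a peripheral structure on $G$ \cite[Corollary 1.14]{DS}.
\item[(R3)] A quasi-isometrically embedded NRH group in $G$ lies in a neighborhood of a peripheral coset, of radius depending only on $(G,\mc{P})$ and the embedding constants \cite[Theorem 4.1]{BDM}.
\item[(R4)] Give each edge at distance $n$ from $1$ in a locally finite Cayley graph the length $(1+n)^{-2}$. The completion of $G$ in the resulting metric is its \emph{Floyd compactification}. The identity of $G$ extends to a continuous map from the Floyd compactification to $G\cup\partial_B(G,\mc{P})$ \cite{Gerasimov}.
\end{itemize}

\subsection{Hierarchical hyperbolicity}\label{subsec:hhg}
We follow the notation of \cite[Section 2]{ABR2}. Each domain $U\in\s$ has a hyperbolic space $\mc{C}U$ and a uniformly coarsely Lipschitz projection $\pi_U\colon G\to\mc{C}U$. The domain is \emph{unbounded} if $\mc{C}U$ is. The $\nest$--maximal domain is $S$. The product region $\PP_W$ consists of the points that project uniformly close to $\rho^W_U$ in each domain $U$ transverse to or properly containing $W$. The following facts are from \cite{BHS2}.

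\begin{itemize}
\item[(H1)] If $d_G(x,y)$ is large, then so is some $d_U(x,y)$. There is $s_0$ such that, for each $x,y$, only finitely many $U$ have $d_U(x,y)\geq s_0$.
\item[(H2)] Any two points are joined by a \emph{hierarchy path}: a uniform quasi-geodesic whose projections are uniform unparametrized quasi-geodesics. Any three points have a \emph{median}, which projects uniformly close to all three sides of the corresponding triangle in each $\mc{C}U$.
\item[(H3)] If $d_U(x,\rho^W_U)\leq r$ for all $U$ transverse to or properly containing $W$, then $d_G(x,\PP_W)$ is bounded in terms of $r$. The set $\PP_W$ projects coarsely onto $\mc{C}U$ when $U\nest W$ or $U\perp W$. Given $x,y\in\PP_W$, there is $z\in\PP_W$ whose projections are uniformly close to those of $x$ for $U\nest W$ and to those of $y$ for $U\perp W$.
\end{itemize}

The vertices of $\partial(G,\s)$ are the points of the Gromov boundaries $\partial\mc{C}U$, and vertices from pairwise orthogonal domains span a simplex. A boundary point $p$ is thus a convex combination of vertices $p_W\in\partial\mc{C}W$, with $W$ ranging over a set $\supp(p)$. Simplices are always closed. By \cite{DHS}, the space $G\cup\partial(G,\s)$ is Hausdorff, compact, and sequentially compact; the boundary is closed in it; and $G$ acts by homeomorphisms that preserve simplices. If $g_n\to p$, then $\pi_W(g_n)\to p_W$ for each $W\in\supp(p)$.

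\begin{thm}[{\cite{ABD,ABR1}; see \cite[Section 2.5]{ABR2}}]\label{thm:max}
The structure on an HHG can be replaced by a \emph{maximized} equivariant structure without changing the compactification or its simplices. For this structure:
\begin{enumerate}
\item the bounded spaces $\mc{C}U$ have uniformly bounded diameter;
\item for each $W\neq S$, there are unbounded domains $U\nest W$ and $U'\perp W$, and $\PP_W$ is quasi-isometric to a product of two unbounded quasi-geodesic spaces;
\item $\mc{C}S$ is obtained from the Cayley graph by joining any two points that lie in a common $\PP_W$ with $W\neq S$, and $G$ acts on $\mc{C}S$ acylindrically.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorems 1.1 and 1.3]{ABR2}}]\label{thm:ABR}
Let $(G,\s)$ be an HHG that is hyperbolic relative to a collection $\mc{P}$ of proper subgroups. The limit sets of the peripheral cosets are pairwise disjoint subcomplexes of $\partial(G,\s)$, and all remaining points are isolated vertices of the complex. Collapsing each of these limit sets gives a quotient map $\partial(G,\s)\to\partial_B(G,\mc{P})$.
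\end{thm}

Finally, an HHG has finitely many conjugacy classes of finite subgroups \cite{HHP}.

\section{Visible compactifications}\label{sec:visible}

In Sections \ref{sec:visible}--\ref{sec:clusters}, we let $G$, $A$, $\mc{H}$, and $X$ be as in Theorem \ref{thm:main}. Put $T=A\cup\bigcup_{H\in\mc{H}}H$, and let $b$ bound the orders of the finite subgroups. The metric $d$, geodesics, and Gromov products all refer to $X$. We identify a path with its set of vertices.

\subsection{Visibility}
A \emph{compactification} of $G$ is a compact metric space $(\bG,\bd)$ containing $G$ as a dense set of isolated points, such that left multiplication extends to an action by homeomorphisms. We write $M=\bG-G$. The next definition is modeled on Karlsson's lemma for Floyd boundaries \cite{Karlsson,Gerasimov}.

\begin{defn}\label{defn:visible}
A compactification is \emph{visible} if $\bd(g_n,h_n)\to0$ in each of the following situations:
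\begin{itemize}
\item[(V1)] $g_n$ and $h_n$ are adjacent in $X$, and $g_n,h_n\to\infty$;
\item[(V2)] $\gp{g_n}{h_n}{1}\to\infty$.
\end{itemize}
\end{defn}

Fix a visible compactification. By (V1), we have $\bd(g,gh)\to0$ as $g\to\infty$ for each fixed $h$. Also by (V1), each $H\in\mc{H}$ has a single limit point $x_H\in M$, which it fixes.

A geodesic with edge labels $t_1,\dots,t_k$ is \emph{efficient} if it minimizes $\sum d_G(1,t_i)$ among geodesics with the same endpoints. Subpaths and translates of efficient geodesics are efficient. Any two vertices are joined by at least one, and only finitely many, efficient geodesics.

\begin{lem}\label{lem:visible}\leavevmode
\begin{enumerate}
\item For each $\varepsilon>0$, there is a finite set $B\subseteq G$ such that every geodesic missing $B$ has $\bd$--diameter less than $\varepsilon$.
\item Suppose $g_n\to\xi$, $g_n^{-1}\to\eta$, and $h_n\to\zeta$, where $g_n,h_n\in G$ and $\xi,\eta,\zeta\in M$. If $\zeta\neq\eta$, then $g_nh_n\to\xi$.
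\end{enumerate}
\end{lem}

\begin{proof}
By (V2), there is $R$ such that geodesics missing the $R$--ball of $X$ about $1$ have $\bd$--diameter less than $\varepsilon/3$. Every geodesic consists of at most two such geodesics and at most $2R+2$ further edges. Applying (V1) to these edges proves (1).

For (2), part (1) gives a finite set $B$ such that, for large $n$, an efficient geodesic from $g_n^{-1}$ to $h_n$ contains some $b_n\in B$. Its translate runs from $1$ through $g_nb_n$ to $g_nh_n$, and $g_nb_n\to\xi$. The efficient geodesics from $1$ to a given finite set have finite union. Hence the subpaths from $g_nb_n$ to $g_nh_n$ eventually miss every finite set, and their diameters tend to $0$.
\end{proof}

\subsection{Leaves}
\begin{defn}
A compact set $K\subseteq M$ is \emph{null} if the $\bd$--diameter of $\{g\}\cup gK$ tends to $0$ as $g\to\infty$. The \emph{leaf} of $x\in M$ with respect to $K$ is $L_x(K)=\{g\in G: x\in gK\}$.
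\end{defn}

By (V1), the finite set $K_0=\{x_H:H\in\mc{H}\}$ is null. For any null set $K$, we have $gL_x(K)=L_{gx}(K)$, and the following hold.
\begin{itemize}
\item[(L1)] The only possible limit point of $L_x(K)$ is $x$. Thus $L_x(K)\cap L_y(K)$ is finite when $x\neq y$.
\item[(L2)] The map $g\mapsto g^{-1}x$ identifies the set of $\stab(x)$--orbits in $L_x(K)$ with a subset of $K$.
\end{itemize}

\begin{lem}\label{lem:hull}
For each null set $K$, there is a null set $K^+\supseteq K$ such that, for all $x\in M$, every efficient geodesic with endpoints in $L_x(K)$ lies in $L_x(K^+)$.
\end{lem}

\begin{proof}
Let $K'$ be the set of $y\in M$ such that $1$ lies on an efficient geodesic with endpoints in $L_y(K)$, and let $K^+$ be its closure. We only need to check that $K^+$ is null. Given $\varepsilon$, choose $B$ as in Lemma \ref{lem:visible}(1), large enough that $\{a\}\cup aK$ has diameter less than $\varepsilon$ for all $a\notin B$. Suppose $g$ lies outside the finite union of the efficient geodesics with endpoints in $B$. If $y\in gK'$, then $g$ lies on an efficient geodesic with endpoints in $L_y(K)$. For one of these endpoints $a$, the subpath from $g$ to $a$ misses $B$. Hence $\bd(g,y)\leq\bd(g,a)+\bd(a,y)<2\varepsilon$.
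\end{proof}

Since $X$ is not locally finite, we need to record the limits of long edges. A \emph{type} is a word $\sigma=\tau_1\cdots\tau_k$ in the alphabet $T\sqcup\mc{H}$. A word $t_1\cdots t_k$ in $T$ \emph{has type $\sigma$} if, for each $i$, either $t_i=\tau_i\in T$ or $t_i\in\tau_i\in\mc{H}$. Define closed relations on $M$ by
\[
\mc{R}_t=\{(ty,y):y\in M\},\qquad \mc{R}_H=\{(x_H,x_H)\}.
\]
Let $\mc{R}_\sigma$ be the set of pairs $(y_0,y_k)$ for which there are $y_1,\dots,y_{k-1}$ with every $(y_{i-1},y_i)\in\mc{R}_{\tau_i}$. Then
\begin{equation}\label{eq:type}
(y,y')\in\mc{R}_\sigma\ \Longrightarrow\ y=\gamma y'\ \text{ for every $\gamma\in G$ represented by a word of type $\sigma$.}
\end{equation}
If $\sigma$ contains a letter from $\mc{H}$, then $\mc{R}_\sigma$ has at most one element.

\begin{lem}\label{lem:types}
Let $K$ be null and $\sigma=\tau_1\cdots\tau_k$ a type. For each $n$, take a path in a leaf $L_{y_n}(K)$ from $1$ to some $\gamma_n$, with label $t_{n,1}\cdots t_{n,k}$ of type $\sigma$. Suppose $t_{n,i}\to\infty$ whenever $\tau_i\in\mc{H}$. Then every accumulation point of the sequence $(y_n,\gamma_n^{-1}y_n)$ lies in $\mc{R}_\sigma$.
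\end{lem}

\begin{proof}
By compactness, it suffices to treat one letter at a time. A letter from $T$ is immediate. For a letter $H$, we have $y_n\in\gamma_nK$ and $\gamma_n^{-1}y_n\in\gamma_n^{-1}K$, while $\gamma_n^{\pm1}\to x_H$. As $K$ is null, both sequences converge to $x_H$.
\end{proof}

For a subgroup $P$, we call a subset of $G$ \emph{$P$--finite} if it is a finite union of orbits $Pg$.

\begin{lem}\label{lem:finite}
Let $K$ be null, $x\in M$, $P=\stab(x)$, and $R\geq0$.
\begin{enumerate}
\item If $E\subseteq L_x(K)$ is $P$--finite, then so is $\{v\in L_x(K):d(v,E)\leq R\}$.
\item For all $v\in L_x(K)$ outside a $P$--finite set, at most $b$ elements $p\in P$ satisfy $d(v,pv)\leq R$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), Lemma \ref{lem:hull} reduces us to showing that the neighbors in $L_x(K^+)$ of a vertex $v$ lie in finitely many $P$--orbits. If infinitely many of them lie in a coset $vH$, then $x=vx_H$ by (L1), and so $vH\subseteq Pv$.

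Suppose (2) fails. By (L2), there are distinct points $y_n\in K$, each fixed by $b+1$ distinct elements $\gamma_{n,0},\dots,\gamma_{n,b}$ with $d(1,\gamma_{n,i})\leq R$. We may assume that $y_n\to y\in K$ and $y_n\neq y$. An efficient geodesic from $1$ to $\gamma_{n,i}$ lies in $L_{y_n}(K^+)$. After passing to a subsequence, for each $i$ these geodesics satisfy the hypotheses of Lemma \ref{lem:types} for some type $\sigma_i$. Thus $(y,y)\in\mc{R}_{\sigma_i}$, and every $\gamma_{n,i}$ fixes $y$ by \eqref{eq:type}. However, the subgroup $\stab(y_n)\cap\stab(y)$ lies in the finite set $L_{y_n}(K)\cap L_y(K)$, so it has at most $b$ elements.
\end{proof}

\section{The density of graphs in a leaf}\label{sec:entropy}

In this section, we show that only a bounded part of a leaf, modulo its stabilizer, can carry invariant graphs that are much denser than their finite subgraphs. The statement is in the spirit of Gaboriau's inequality for systems of isometries with independent generators \cite{Gaboriau}, although here there is no invariant metric or measure.

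Fix a null set $K$ and a point $x\in M$, and let $P=\stab(x)$. A \emph{$P$--graph} is a directed graph with an action of $P$, without loops but possibly with multiple edges, that has finitely many orbits of edges and whose vertex set is a non-empty $P$--finite subset of $G$. The action on vertices is by left multiplication, so it is free and the graph is locally finite. The \emph{density} of a $P$--graph is the number of edge orbits divided by the number of vertex orbits. The graph is \emph{$\ell$--short} if the endpoints of each edge are at distance at most $\ell$ in $X$. It is \emph{$\alpha$--sparse} if each finite set $F$ of vertices spans at most $\alpha|F|$ edges.

\begin{thm}\label{thm:density}
For all $\ell\geq1$ and $0<\alpha<\beta$, there is a $P$--finite set $E\subseteq L_x(K)$ such that every $\ell$--short, $\alpha$--sparse $P$--graph with vertices in $L_x(K)-E$ has density at most $\beta$.
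\end{thm}

The proof takes a limit of random walks in the manner of Benjamini and Schramm \cite{BS}. It then compares entropy with spectral radius, as Avez \cite{Avez} and Nevo \cite{Nevo} did for random walks on groups. We write $\KL(\mu\|\nu)=\int\log\frac{d\mu}{d\nu}\,d\mu$ for relative entropy. The Hellinger affinity of two measures is $\Aff(\mu,\nu)=\int\sqrt{\frac{d\mu}{d\omega}\frac{d\nu}{d\omega}}\,d\omega$, where $\omega$ is any measure dominating both.

\begin{proof}
Suppose not. Then there are $\ell$--short, $\alpha$--sparse $P$--graphs $\Gamma_1,\Gamma_2,\dots$ of density greater than $\beta$ whose vertex sets $V_j\subseteq L_x(K)$ are pairwise disjoint. Assign to each edge, $P$--equivariantly, an efficient geodesic between its endpoints. After replacing $K$ by $K^+$, these geodesics lie in $L_x(K)$. Fix $\beta'\in(\alpha,\beta)$.

\medskip\noindent{\bf Step 1:} Reducing to finitely many types.

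For $t\in T$, let $a_j(t)$ be the proportion of edge orbits of $\Gamma_j$ whose geodesics use the label $t$ or $t^{-1}$. Then $\sum_ta_j(t)\leq2\ell$. Pass to a subsequence so that $a_j(t)\to a(t)$ for each $t$. As $\sum_t a(t)\leq2\ell$, there is a finite symmetric set $T_0$ with $A\subseteq T_0\subseteq T$ and $\sum_{t\notin T_0}a(t)<1-\beta'/\beta$. Exhaust $T$ by finite symmetric sets $T_0\subseteq T_1\subseteq\cdots$. After passing to a further subsequence,
\[
\sum_{t\in T_j-T_0}a_j(t)<1-\beta'/\beta\quad\text{for all }j.
\]
Delete the edges of $\Gamma_j$ that use a label in $T_j-T_0$. The density remains greater than $\beta'$.

For each $t\in T-T_0$, fix a member of $\mc{H}$ containing $t$. Replacing each such letter by this subgroup assigns a type to every remaining edge, traversed in either direction. These types lie in a finite set $\Sigma$ that does not depend on $j$. The replaced letters in $\Gamma_j$ lie outside $T_j$, so they tend to infinity with $j$.

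\medskip\noindent{\bf Step 2:} Passing to non-amenable subgraphs.

Replace $\Gamma_j$ by a $P$--invariant induced subgraph that maximizes the number of edge orbits minus $\beta'$ times the number of vertex orbits. The maximum is positive, so the subgraph is non-empty. By maximality, any $k$ of its vertex orbits meet at least $\beta'k$ of its edge orbits.

Let $F\subseteq V_j$ be finite. An edge orbit joining the vertex orbits $O$ and $O'$ contains at least $\max\{|F\cap O|,|F\cap O'|\}$ edges that meet $F$. Apply the previous paragraph to the orbits $O$ with $|F\cap O|\geq k$, and sum over $k\geq1$. This shows that at least $\beta'|F|$ edges meet $F$. At most $\alpha|F|$ of them have both endpoints in $F$. The number with exactly one endpoint in $F$ is therefore at least $\kappa\sum_{v\in F}\deg v$, where $\kappa=\frac12(1-\alpha/\beta')$.

From now on we ignore the directions of edges. Let $m$ be the degree function on $V_j$, scaled so that its sum over a set of orbit representatives is $1$. Let $\mathsf{W}$ be the transition operator of simple random walk on $\Gamma_j$. By Cheeger's inequality \cite[Theorem 6.7]{LP}, there is $\theta<1$, depending only on $\kappa$, such that
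\begin{equation}\label{eq:gap}
\|\mathsf{W}\|_{\ell^2(V_j,m)}\leq\theta .
\end{equation}

\medskip\noindent{\bf Step 3:} The limiting process.

Run simple random walk $v_0,v_1,\dots$ on $\Gamma_j$, with $v_0$ chosen among the orbit representatives according to $m$. Write $\mathbb{P}_j$ and $\mathbb{E}_j$ for probability and expectation. For each $g\in G$, \eqref{eq:gap} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:transient}
\mathbb{P}_j(v_0^{-1}v_n=g)\leq\theta^n\sum_{u\in P\backslash G}\sqrt{m(u)m(ug)}\leq\theta^n,
\end{equation}
where $m$ is extended by zero.

Consider the points $v_k^{-1}x\in K$ together with the types of the steps from $v_{k-1}$ to $v_k$. Since $m$ is stationary for the walk on the finite graph $P\backslash\Gamma_j$, these form a stationary process, which we extend to all $k\in\mathbb{Z}$. Along a subsequence of $j$, its laws on the compact space $(K\times\Sigma)^{\mathbb{Z}}$ converge weakly to the law of a stationary process $(z_k,\sigma_k)_{k\in\mathbb{Z}}$. By Lemma \ref{lem:types}, almost surely $(z_{k-1},z_k)\in\mc{R}_{\sigma_k}$ for all $k$.

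\begin{claim}\label{claim:determined}
Almost surely, $z_0$ is a measurable function of $(\sigma_k)_{k\geq1}$, and also of $(\sigma_k)_{k\leq0}$.
\end{claim}

\begin{proof}
If some $\sigma_k$ with $k\geq1$ contains a letter from $\mc{H}$, then $(z_0,z_k)$ is the only element of $\mc{R}_{\sigma_1\cdots\sigma_k}$. Otherwise, each word $\sigma_1\cdots\sigma_n$ spells an element $\gamma_n\in G$, and $z_0=\gamma_nz_n\in\gamma_nK$. By \eqref{eq:transient}, this word spells a given $g$ with probability at most $\theta^n$. The Borel--Cantelli lemma gives $\gamma_n\to\infty$ almost surely, and so $z_0=\lim\gamma_n$ because $K$ is null. The same argument applies to the past, using the inverses of the words $\sigma_{1-n}\cdots\sigma_0$.
\end{proof}

Let $\nu$ be the law of $z_0$. We will obtain incompatible bounds for the quantities
\[
\Phi_j(n)=\mathbb{E}_j\,\Aff(v_0\nu,v_n\nu)=\mathbb{E}_j\,\Aff(\nu,v_0^{-1}v_n\nu).
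\]

\medskip\noindent{\bf Step 4:} A subexponential lower bound.

Let $h_n$ be the Shannon entropy of $(\sigma_1,\dots,\sigma_n)$, and let $h=\lim h_n/n$. For a stationary process on a finite alphabet, the conditional entropy of this block given $(\sigma_k)_{k\leq0}$ is $nh$. So is its conditional entropy given $(\sigma_k)_{k>n}$. By Claim \ref{claim:determined}, the mutual information of the block with $z_0$ is therefore at most $h_n-nh$, and likewise with $z_n$.

For a block $w\in\Sigma^n$ of probability $p(w)>0$, let $\nu_w$ and $\nu_w'$ be the conditional laws of $z_0$ and $z_n$ given $w$. The two bounds on mutual information read
\begin{equation}\label{eq:information}
\sum_wp(w)\KL(\nu_w\|\nu)\leq h_n-nh,\qquad \sum_wp(w)\KL(\nu'_w\|\nu)\leq h_n-nh.
\end{equation}
Suppose $\gamma$ is represented by a word whose type is the concatenation of $w$. Then $\nu_w=\gamma\nu'_w$ by \eqref{eq:type}, so $\nu_w$ is absolutely continuous with respect to both $\nu$ and $\gamma\nu$. Jensen's inequality gives
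\[
\Aff(\nu,\gamma\nu)\geq\int\Big(\frac{d\nu_w}{d\nu}\cdot\frac{d\nu_w}{d(\gamma\nu)}\Big)^{-1/2}d\nu_w
\geq\exp\Big(-\tfrac12\KL(\nu_w\|\nu)-\tfrac12\KL(\nu'_w\|\nu)\Big).
\]
This applies to $\gamma=v_0^{-1}v_n$ whenever the first $n$ steps of the walk on $\Gamma_j$ have types $w$, an event whose probability tends to $p(w)$. By \eqref{eq:information} and Jensen's inequality again,
\begin{equation}\label{eq:lower}
\liminf_{j\to\infty}\Phi_j(n)\geq e^{-(h_n-nh)}.
\end{equation}

\medskip\noindent{\bf Step 5:} An exponential upper bound.

For $y\neq x$, the set $Z_y=L_x(K)\cap L_y(K)$ is finite by (L1). If $u\in V_j$, then $u\nu$ is supported on $uK$, and $u\in Z_y$ for each $y\in uK-\{x\}$. For $g\in G$, we can therefore define $f_g\colon V_j\to[0,1]$ by
\[
f_g(u)^2=\int_{uK-\{x\}}\frac{\mathbf{1}_{Z_y}(g)}{|Z_y|}\,d(u\nu)(y).
\]
We have $\sum_gf_g(u)^2\leq1$, and $f_{pg}(pu)=f_g(u)$ for $p\in P$.

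Let $\eta_j=\max_{u\in V_j}\nu(\{u^{-1}x\})$. The sets $\{u^{-1}x:u\in V_j\}$ are pairwise disjoint by (L2), so $\eta_j\to0$. For $u,v\in V_j$, the point $x$ contributes at most $\eta_j$ to $\Aff(u\nu,v\nu)$. Split the rest of that integral using the weights $\mathbf{1}_{Z_y}(g)/|Z_y|$, and apply the Cauchy--Schwarz inequality to each part. This gives
\[
\Aff(u\nu,v\nu)\leq\eta_j+\sum_{g\in G}f_g(u)f_g(v).
\]
Since $P$ acts freely on $G$, a sum over $P$--orbits of triples $(u,v,g)$ can be computed by restricting either $u$ or $g$ to orbit representatives. Hence, by \eqref{eq:gap},
\begin{align*}
\Phi_j(n)-\eta_j&\leq\sum_{u\in P\backslash V_j}\ \sum_{v\in V_j}\ \sum_{g\in G}m(u)\mathsf{W}^n(u,v)f_g(u)f_g(v)
=\sum_{g\in P\backslash G}\langle f_g,\mathsf{W}^nf_g\rangle_{m}\\
&\leq\theta^n\sum_{g\in P\backslash G}\ \sum_{u\in V_j}m(u)f_g(u)^2
=\theta^n\sum_{u\in P\backslash V_j}m(u)\sum_{g\in G}f_g(u)^2\leq\theta^n.
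\end{align*}
Together with \eqref{eq:lower}, this gives $h_n-nh\geq n\log(1/\theta)$ for all $n$, contradicting $h_n/n\to h$.
\end{proof}

\section{Constructing the peripheral subgroups}\label{sec:clusters}

In this section, we prove Theorem \ref{thm:main}. The peripheral subgroups will be the stabilizers of clusters. We show that clusters are quasiconvex (Section \ref{subsec:qc}) and then that coning them off gives a fine graph (Section \ref{subsec:fine}).

Fix an integer $D\geq100\delta$. The proof of Lemma \ref{lem:chain} imposes finitely many further lower bounds on $D$, which depend only on $\delta$ and the function in (Ac).

\subsection{Clusters}
For $F\subseteq G$, let $\hull(F)$ be the union of the efficient geodesics with endpoints in $F$. For $x\in M$, let $\Omega_x=L_x(K_0)$. This is the union of the cosets $gH$, with $H\in\mc{H}$, whose limit point is $x$. It is $\stab(x)$--finite by (L2).

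\begin{defn}
A non-empty finite set $F\subseteq\Omega_x$ is \emph{tight} if $d(\hull(F_1),\hull(F_2))\leq D$ for every partition of $F$ into non-empty sets $F_1$ and $F_2$.
\end{defn}

If $F,F'\subseteq\Omega_x$ are tight and $d(\hull(F),\hull(F'))\leq D$, then $F\cup F'$ is tight. Indeed, a partition of the union either divides $F$, divides $F'$, or has parts $F$ and $F'$. Since singletons are tight, lying in a common tight set is an equivalence relation on $\Omega_x$. We call its classes \emph{clusters}. The same observation shows that
\begin{equation}\label{eq:separated}
d(\hull(C),\hull(C'))>D\quad\text{for distinct clusters }C,C'\subseteq\Omega_x.
\end{equation}

Adjacent points of $\Omega_x$ lie in the same cluster, so every cluster contains a coset of a member of $\mc{H}$. Thus a cluster $C\subseteq\Omega_x$ is infinite, and $x$ is its unique limit point. The group $G$ permutes the set of all clusters with finitely many orbits, and each element of $G$ lies in at most $|\mc{H}|$ clusters. An element of $\stab(x)$ that takes a point of $C$ into $C$ must preserve $C$. Hence $\stab(C)$ has finitely many orbits on $C$, and it too has $x$ as its unique limit point.

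\subsection{Clusters are quasiconvex}\label{subsec:qc}
Tightness forces hulls to branch at a uniform rate.

\begin{lem}\label{lem:branch}
Let $F$ be tight, and let $v$ lie on a geodesic between $a,a'\in F$. Every closed interval of length $2D$ in $[0,d(v,a)]$ contains $\gp{a}{c}{v}$ for some $c\in F$.
\end{lem}

\begin{proof}
The function $\psi(y)=\gp{a}{y}{v}$ is $1$--Lipschitz, with $\psi(a')=0$ and $\psi(a)=d(v,a)$. If $y$ lies on a geodesic $[c,c']$, then
\[
\min\{\psi(c),\psi(c')\}-2\delta\leq\psi(y)\leq\max\{\psi(c),\psi(c')\}+\delta.
\]
The first inequality follows from $\gp{c}{y}{v}\geq\gp{c}{c'}{v}$. The second holds because $y$ is $\delta$--close to $[v,c]\cup[v,c']$ and $\psi$ is non-decreasing along geodesics from $v$. An interval of length $2D$ missing $\psi(F)$ would thus divide $F$ into two non-empty parts whose hulls are at distance at least $2D-3\delta>D$.
\end{proof}

\begin{prop}\label{prop:qc}
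For each cluster $C$, the set $\hull(C)$ lies in a bounded neighborhood of $C$ in $X$.
\end{prop}

\begin{proof}
Let $C\subseteq\Omega_x$, $P=\stab(x)$, and $L=L_x(K_0^+)$, so that $\hull(\Omega_x)\subseteq L$. Set
\[
N=40b,\qquad\lambda=(3N+3)D,\qquad\ell=\lambda+2D.
\]
Let $E\subseteq L$ be the $P$--finite set given by Theorem \ref{thm:density} for this $\ell$, with $\alpha=50b$ and $\beta=60b$. Enlarge $E$ to contain $\Omega_x$ and the exceptional set of Lemma \ref{lem:finite}(2) for $R=D$. By Lemma \ref{lem:finite}(1), the points of $L$ within distance $\ell$ of $E$ form a finite number $n_0$ of $P$--orbits.

Let $F\subseteq C$ be tight. Choose a maximal subset $V_0\subseteq\hull(F)$ such that $d(Pv,Pv')>D$ for distinct $v,v'\in V_0$. Put $n=|V_0|$ and $V=PV_0$. Each point of $\hull(F)$ is within $D$ of $V$.

\begin{claim}
$n\leq4n_0$.
\end{claim}

\begin{proof}
We may assume $n>n_0$. We build a $P$--graph $\Gamma$ with vertex set $V-E$.

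At least $n-n_0$ points $v\in V_0$ satisfy $d(v,E)>\ell$. Fix one of them. It lies on an efficient geodesic between some $a,a'\in F$, and $d(v,F)>\ell$. By Lemma \ref{lem:branch}, there are $c_1,\dots,c_N\in F$ with
\[
(3i-2)D\leq\gp{a}{c_i}{v}\leq3iD.
\]
The point at distance $\lambda$ from $v$ on $[v,c_i]$ is $\delta$--close to $[v,a]\cup[a,c_i]$, where these two geodesics are chosen in $\hull(F)$. It is therefore within $2D$ of some $w_i\in V$. We get
\[
|d(v,w_i)-\lambda|\leq2D,\qquad\gp{c_i}{w_i}{v}\geq(3N+1)D,\qquad\gp{a}{w_i}{v}\geq D-\delta.
\]
In particular, $w_i\notin E$. If $w_i=w_j$ with $i<j$, then $\gp{c_i}{c_j}{v}\geq3ND$. This gives $\gp{a}{c_i}{v}\geq\gp{a}{c_j}{v}-\delta$, which is false. Define $w'_1,\dots,w'_N$ in the same way using $a'$. Since $\gp{a}{a'}{v}=0$, no $w_i$ equals a $w'_j$. Draw an edge from $v$ to each of these $2N$ distinct points. Do this for each such $v$, and extend $P$--equivariantly. The resulting graph $\Gamma$ is $\ell$--short and has density at least $80b(n-n_0)/n$.

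Call an edge from $v$ to $w$ \emph{outward} if $\gp{1}{w}{v}\leq2\delta$. We check that at most $N$ of the edges leaving any vertex $v$ fail to be outward, using the notation above after translating by an element of $P$. One of $\gp{a}{1}{v}$ and $\gp{a'}{1}{v}$ is at most $\delta$, say the first. Then $\min\{\gp{a}{w_i}{v},\gp{w_i}{1}{v}\}\leq2\delta$, so the edges to all of the $w_i$ are outward.

Next, fix a vertex $w$. If there is an outward edge from $v$ to $w$, then $v$ is within $3\delta$ of a fixed geodesic $[1,w]$, and $|d(v,w)-\lambda|\leq2D$. All such $v$ lie within $3\delta$ of one segment of length at most $5D$, so they are covered by ten sets of diameter at most $D$. Each of these sets meets at most one $P$--orbit in $V$, and so contains at most $b$ points of $V-E$. Thus at most $10b$ outward edges end at $w$.

Counting outward edges by their terminal vertices and the other edges by their initial vertices shows that $\Gamma$ is $50b$--sparse. By the choice of $E$, we have $80b(n-n_0)\leq60bn$.
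\end{proof}

Each $v\in\hull(F)$ is within $D$ of $pv_0$ for some $p\in P$ and $v_0\in V_0$. As $pv_0\in\hull(pC)$, \eqref{eq:separated} gives $pC=C$. Hence $d(v,C)$ is within $D$ of $d(v_0,C)$. The function $d(\cdot,C)$ therefore takes at most $4n_0(2D+1)$ values on $\hull(F)$. These values form an interval of integers containing $0$, so they are at most $4n_0(2D+1)$. This bound does not depend on $F$, and any two points of $C$ lie in a tight subset of $C$.
\end{proof}

\subsection{Fineness}\label{subsec:fine}
An \emph{escaping chain} consists of clusters $C_1,\dots,C_m$ with $C_i\neq C_{i+1}$, and elements $u_i,u'_i\in C_i$. All of these depend on an index $n$ that we suppress, while $m\geq1$ is fixed. We require that
\begin{itemize}
\item $u_i^{-1}u'_i\to\infty$ as $n\to\infty$, for each $i$; and
\item the clusters $u_i^{-1}C_i$ and $(u'_i)^{-1}C_i$ and the elements $(u'_i)^{-1}u_{i+1}$ do not depend on $n$.
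\end{itemize}
Let $x_i$ be the limit point of $C_i$. The points $u_i^{-1}x_i$, $(u_i')^{-1}x_i$, and $(u'_i)^{-1}x_{i+1}$ do not depend on $n$. The reverse of an escaping chain is also an escaping chain.

\begin{lem}\label{lem:chain}
For every escaping chain, $u_1^{-1}u'_m\to u_1^{-1}x_1$ in $\bG$.
\end{lem}

\begin{proof}
\emph{Case 1: $x_1=\dots=x_m$.} The element $u_1^{-1}u'_m$ lies in the fixed set $u_1^{-1}\Omega_{x_1}$, so by (L1) it suffices to show that it tends to infinity. This is given if $m=1$, so let $m\geq2$. The constants $c_1,c_2,c_3$ below depend only on $\delta$ and the function in (Ac).

The sets $Y_i=\hull(C_i)$ are $2\delta$--quasiconvex. For $i<m$, choose a shortest geodesic $[p'_i,p_{i+1}]$ from $Y_i$ to $Y_{i+1}$ whose translate by $(u'_i)^{-1}$ does not depend on $n$. Its length exceeds $D$ by \eqref{eq:separated}. Put $p_1=u_1$ and $p_{m+1}=u'_m$. Since these geodesics are shortest,
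\begin{equation}\label{eq:bridge}
\gp{p_{i+1}}{y}{p'_i}\leq c_1\ \text{ for }y\in Y_i,\qquad\gp{p'_i}{y}{p_{i+1}}\leq c_1\ \text{ for }y\in Y_{i+1}.
\end{equation}

We claim that $\gp{p'_{i-1}}{p_{i+1}}{p_i}\leq c_2$ for $2\leq i\leq m$ and all large $n$. For $i=m$, this is \eqref{eq:bridge}. Let $i<m$. If $d(p_i,p'_i)>2c_1+\delta$, then \eqref{eq:bridge} gives $\gp{p'_i}{p_{i+1}}{p_i}>c_1+\delta$ and $\gp{p'_{i-1}}{p'_i}{p_i}\leq c_1$, so the product in question is at most $c_1+\delta$. Otherwise, the geodesics $[p_i,p'_{i-1}]$ and $[p'_i,p_{i+1}]$ start within $2c_1+\delta$ of each other. There is then $r=r(\delta)$ such that, for $R\leq D$, their initial segments of length $R$ are pointwise $r$--close whenever the product exceeds $R+r$. Take $R=R(r)$. The two geodesics are the translates by $u_i$ and $u'_i$ of fixed geodesics, so (Ac) would confine $u_i^{-1}u'_i$ to a finite set. This cannot happen for large $n$, proving the claim.

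By \eqref{eq:bridge}, we have $\gp{p_{i-1}}{p'_{i-1}}{p_i}\geq D-c_1$. For large $D$, the claim therefore gives $\gp{p_{i-1}}{p_{i+1}}{p_i}\leq c_2+\delta$. It follows by descending induction that
\[
\gp{p_{i-1}}{p_{m+1}}{p_i}\leq c_2+2\delta\qquad(2\leq i\leq m).
\]
Indeed, the inequality for $i+1$ and $d(p_i,p_{i+1})>D$ give $\gp{p_{i+1}}{p_{m+1}}{p_i}>D-c_2-2\delta$, which implies the inequality for $i$ when $D>2c_2+4\delta$.

The case $i=2$ and \eqref{eq:bridge} show that $p_2$ and $p'_1$ lie within some $c_3$ of any geodesic $[u_1,u'_m]$. Suppose $u_1^{-1}u'_m$ were constant along a subsequence. Then $u_1^{-1}u'_1$ would carry a fixed pair of points at distance greater than $D$ into the $c_3$--neighborhood of a fixed finite set. For $D\geq R(c_3)$, this contradicts (Ac).

\emph{Case 2: $x_i\neq x_{i+1}$ for some $i$.} We induct on $m$. Put $g=u_1^{-1}u'_i$ and $h=(u'_i)^{-1}u'_m$. Applying the inductive hypothesis to $C_1,\dots,C_i$, to its reverse, and to $C_{i+1},\dots,C_m$ gives
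\[
g\to u_1^{-1}x_1,\qquad g^{-1}\to(u'_i)^{-1}x_i,\qquad h\to(u'_i)^{-1}x_{i+1}.
\]
The last two limits differ, so $gh\to u_1^{-1}x_1$ by Lemma \ref{lem:visible}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Form a graph $Y$ from the Cayley graph of $(G,A)$ by adding a vertex for each cluster and joining it to every element of that cluster. This graph is connected, and $G$ acts on it with finite edge stabilizers and finitely many orbits of edges. The infinite vertex stabilizers are the stabilizers of clusters, and each of these has exactly one limit point in $\bG$.

Each coset of a member of $\mc{H}$ lies in a cluster, and there are finitely many orbits of clusters. By Proposition \ref{prop:qc}, the graph $Y$ is therefore quasi-isometric to the graph obtained from $X$ by joining any two points that lie in the hull of a common cluster. Coning off connected, uniformly quasiconvex subgraphs in this way preserves hyperbolicity \cite[Proposition 2.6]{KR}. Thus $Y$ is hyperbolic.

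If $Y$ is not fine, there is a sequence of distinct circuits of the same length through the vertex $1$. Starting at $1$, each circuit is a sequence of edges labeled by $A$ and of passages $u,C,u'$ through cluster vertices. Only finitely many clusters contain $1$. After passing to a subsequence, we may thus assume that the order of edges and passages, the labels, and the clusters $u^{-1}C$ and $(u')^{-1}C$ are constant, and that each $u^{-1}u'$ is constant or tends to infinity. As the circuits are distinct, the second alternative occurs. The passages where it occurs form an escaping chain with $u_1$ and $u'_m$ constant, contradicting Lemma \ref{lem:chain}. Hence $Y$ is fine, and $G$ is hyperbolic relative to representatives of the cluster stabilizers.

Finally, let $C\subseteq\Omega_{x_H}$ be the cluster containing $1$. If $t\in T$ fixes $x_H$, then $t\in\Omega_{x_H}$ and $d(1,t)\leq1$. So $t\in C$, and hence $tC=C$. This proves the last assertion.
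\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:malnormal}]
Let $J$ be an infinite, finitely generated subgroup of a hyperbolic group $G$, and choose $A$ to contain generators of $J$. Take an element of $J$ of infinite order, and let $H$ be the maximal virtually cyclic subgroup containing it. Since $G$ is hyperbolic relative to $H$, the hypotheses of Theorem \ref{thm:main} hold with $\mc{H}=\{H\}$ \cite[Proposition 5.4]{Osin}.

There are countably many almost malnormal quasiconvex subgroups $P_i$ containing $J$, and each contains $H$. The group $G$ is hyperbolic relative to each $P_i$ \cite[Theorem 7.11]{Bowditch}. The space $G\cup\partial_B(G,\{P_i\})$ is the quotient of the Gromov compactification that collapses the limit set of each coset of $P_i$ \cite{Tran}. Let $\bG$ be the closure of the diagonal copy of $G$ in the product of these spaces. It is a quotient of the Gromov compactification in which each coset of $H$ has one limit point, and $\stab(x_H)=\bigcap P_i$.

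Two elements are close in $\bG$ if a word geodesic between them is far from $1$. This gives (V2), because word geodesics are uniformly Hausdorff close in $X$ to geodesics of $X$. It also gives (V1), because the cosets of $H$ are uniformly quasiconvex, only finitely many meet a given finite set, and each has one limit point.

Theorem \ref{thm:main} now provides a peripheral subgroup $Q$ containing $J$ and $H$, whose only limit point is $x_H$. Thus $Q\leq\bigcap P_i$. By (R1), the subgroup $Q$ is almost malnormal and quasiconvex, so it is itself one of the $P_i$.
\end{proof}

\section{Hierarchically hyperbolic groups and their boundaries}\label{sec:hhg}

In this section, $G$ is an infinite HHG and $\s$ is a maximized structure as in Theorem \ref{thm:max}. We first check that Theorem \ref{thm:main} applies. We then use it twice, to prove Theorems \ref{thm:canonical} and \ref{thm:boundary}. Neighborhoods and Hausdorff distances in $G$ now refer to $d_G$.

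\subsection{Coning off subgroups}
We do not assume that product regions have cocompact stabilizers. The next lemma shows that enough of them do.

\begin{lem}\label{lem:weak}
There is a finite collection $\mc{H}$ of infinite subgroups, each at finite Hausdorff distance from some $\PP_V$ with $V\neq S$, such that the identity of $G$ is a quasi-isometry from the Cayley graph $X$ for $A\cup\bigcup_{H\in\mc{H}}H$ to $\mc{C}S$.
\end{lem}

\begin{proof}
We begin with a finiteness statement.

\begin{claim}\label{claim:domains}
There is a finite set $\mf{F}$ of unbounded, non-maximal domains such that, for all $W\neq S$ and $x\in\PP_W$, the set $x\mf{F}$ contains a domain nested in $W$ and a domain orthogonal to $W$.
\end{claim}

\begin{proof}
By (H3) and Theorem \ref{thm:max}(2), there are points $x'$ arbitrarily far from $x$ such that $d_U(x,x')$ is uniformly bounded for all $U$ not nested in $W$. Every point on a hierarchy path from $x$ to $x'$ has the same property, with a uniform bound $s_1$. Take $s$ much larger than $s_0$, $s_1$, and the diameters of the bounded domains. By (H1), the path contains a point $x''$, within a uniform distance $r$ of $x$, such that $d_U(x,x'')>s$ for some $U$. This $U$ is unbounded and nested in $W$. The same argument gives an unbounded $U\perp W$. In both cases, $x^{-1}U$ belongs to the set of domains $U'$ with $d_{U'}(1,g)\geq s_0$ for some $g$ in the $r$--ball about $1$. This set is finite by (H1).
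\end{proof}

Suppose $V\neq S$ is $\nest$--minimal among unbounded domains. Claim \ref{claim:domains} gives $x^{-1}V\in\mf{F}$ for every $x\in\PP_V$, so $\PP_V$ lies in finitely many cosets $\stab(V)g$. Also, $g\PP_V$ is uniformly Hausdorff close to $\PP_{gV}$ for all $g$. Hence $\stab(V)$ and $\PP_V$ are at finite Hausdorff distance. For each $U\in\mf{F}$, choose such a minimal domain $V_U\nest U$, and put $H_U=\stab(V_U)$. Let $\mc{H}=\{H_U:U\in\mf{F}\}$.

Edges of $X$ have bounded length in $\mc{C}S$. Conversely, let $x,y\in\PP_W$ with $W\neq S$, and let $z$ be as in (H3). Choose $U\in\mf{F}$ with $xU\nest W$, and put $V=xV_U$. The coset $xH_U$ is uniformly Hausdorff close to $\PP_V$. The projections of $x$ and $z$ are uniformly close except in domains orthogonal to $W$, and those domains are orthogonal to $V$. By (H3), the point $z$ is uniformly close to $\PP_V$, and hence to $xH_U$. This bounds the distance from $x$ to $z$ in $X$.

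Similarly, choose $U'\in\mf{F}$ with $yU'\perp W$. The projections of $y$ and $z$ are uniformly close except in domains nested in $W$, and those are orthogonal to $yV_{U'}$. So $z$ is uniformly close to $yH_{U'}$. Thus edges of $\mc{C}S$ have bounded length in $X$.
\end{proof}

By Theorem \ref{thm:max}(3), the graph $X$ is hyperbolic and the action on it is acylindrical. As $G$ has finitely many conjugacy classes of finite subgroups, the hypotheses of Theorem \ref{thm:main} hold. To recognize visible compactifications, put
\[
\langle g,h\rangle=\sup_{U\in\s}\ \gp{\pi_U(g)}{\pi_U(h)}{\pi_U(1)}.
\]

\begin{lem}\label{lem:test}
A compactification $\bG$ is visible if both of the following hold:
\begin{itemize}
\item[(a)] $\bd(g_n,h_n)\to0$ whenever $\langle g_n,h_n\rangle\to\infty$;
\item[(b)] each $\PP_W$ with $W\neq S$ has exactly one limit point.
\end{itemize}
\end{lem}

\begin{proof}
Condition (V2) follows from (a) and Lemma \ref{lem:weak}. If $g_n\to\infty$ and $d_G(g_n,h_n)$ is bounded, then $\langle g_n,h_n\rangle\to\infty$ by (H1). This gives (V1) for edges labeled by $A$. It also shows that sets at finite Hausdorff distance have the same limit points.

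It remains to consider $g_n,h_n\to\infty$ with $h_n\in g_nH$, where $H\in\mc{H}$ is Hausdorff close to $\PP_V$. Passing to a subsequence, either the coset $g_nH$ is constant or $d_G(1,g_nH)\to\infty$. In the first case, (b) applies. In the second, (H3) gives domains $U_n$, transverse to or properly containing $g_nV$, such that $d_{U_n}(1,\rho^{g_nV}_{U_n})\to\infty$. Both $g_n$ and $h_n$ project uniformly close to $\rho^{g_nV}_{U_n}$, so (a) applies.
\end{proof}

\subsection{The canonical structure}

\begin{proof}[Proof of Theorem \ref{thm:canonical}]
We check that the Floyd compactification is visible. Uniform quasi-geodesics of $(G,d_G)$ that stay far from $1$ have small Floyd diameter \cite{Karlsson}. If $\langle g,h\rangle$ is large, then a hierarchy path from $g$ to $h$ stays far from $1$ in some projection, and hence in $G$. This gives (a). In a product of two unbounded quasi-geodesic spaces, two points far from the basepoint are joined by at most four uniform quasi-geodesics that stay far from it, obtained by moving one coordinate at a time. This gives (b).

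Let $\mc{Q}_G$ be the peripheral structure that Theorem \ref{thm:main} provides. If $\mc{P}$ is any peripheral structure, then each $Q\in\mc{Q}_G$ has exactly one limit point in $G\cup\partial_B(G,\mc{P})$ by (R4). So $Q$ is conjugate into a member of $\mc{P}$ by (R1).

Suppose some $Q\in\mc{Q}_G$ has a peripheral structure $\mc{J}$, possibly empty, consisting of proper subgroups. By (R2), we may take $\mc{P}=(\mc{Q}_G-\{Q\})\cup\mc{J}$ above, so some $gQg^{-1}$ lies in a member of $\mc{P}$. Almost malnormality of $\mc{Q}_G$ forces that member to belong to $\mc{J}$ and forces $g\in Q$. This is impossible, as the members of $\mc{J}$ are proper subgroups of $Q$. Hence $Q$ is NRH.

If $\mc{P}$ is another peripheral structure consisting of NRH subgroups, then each of its members is conjugate into a member of $\mc{Q}_G$ by (R1) and (R3). As both collections are almost malnormal, they agree up to conjugacy.
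\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:qi}]
By Theorem \ref{thm:canonical} and \cite[Theorem 4.8]{BDM}, a group quasi-isometric to $G$ is hyperbolic relative to subgroups quasi-isometric to members of $\mc{Q}_G$. These subgroups are NRH, since relative hyperbolicity is a quasi-isometry invariant \cite{Drutu}. Applying (R3) to the quasi-isometry and to a quasi-inverse shows that it matches the peripheral cosets up to uniform Hausdorff distance. Such a quasi-isometry induces a homeomorphism of Bowditch boundaries \cite{Groff}.
\end{proof}

\subsection{The largest quotient of the boundary}

\begin{lem}\label{lem:function}
Let $f\colon G\cup\partial(G,\s)\to\mathbb{R}$ be continuous and constant on every simplex. Then $f(g_n)-f(h_n)\to0$ whenever $\langle g_n,h_n\rangle\to\infty$. Moreover, $f$ has a limit at infinity along each $\PP_W$ with $W\neq S$.
\end{lem}

\begin{proof}
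Suppose first that $g_n\to p\in\partial(G,\s)$ and that $\pi_U(g_n)\to\xi\in\partial\mc{C}U$ for some $U$. We show that $f(p)=f(\xi)$. Take $W\in\supp(p)$, so that $\pi_W(g_n)\to p_W$. By the consistency axiom, $U$ and $W$ are not transverse. If one were properly nested in the other, the bounded geodesic image axiom would bound the projections of the sequence to the smaller domain. So either $U=W$ and $\xi=p_W$, or $U\perp W$ and $\xi$ is adjacent to $p_W$. In both cases, $f(\xi)=f(p_W)=f(p)$.

Now let $\langle g_n,h_n\rangle\to\infty$, and let $m_n$ be a median of $1,g_n,h_n$. Then $m_n$, $g_n$, and $h_n$ all tend to infinity. Any subsequence has a further subsequence along which they converge to boundary points $r$, $p$, and $q$, respectively. Take $U\in\supp(r)$. The points $\pi_U(m_n)$ converge to $r_U$ and lie uniformly close to geodesics from $\pi_U(1)$ to $\pi_U(g_n)$. Hence $\pi_U(g_n)\to r_U$, and likewise $\pi_U(h_n)\to r_U$. The first paragraph gives $f(p)=f(r_U)=f(q)$.

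Finally, a limit point of $\PP_W$ is supported on domains nested in or orthogonal to $W$, since the other projections of $\PP_W$ are bounded. There are vertices of both kinds by Theorem \ref{thm:max}(2), and every vertex of the first kind is adjacent to every vertex of the second. Therefore $f$ is constant on the limit set of $\PP_W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
Let $\Psi\colon\partial(G,\s)\to\partial_B(G,\mc{Q}_G)$ be the quotient map of Theorem \ref{thm:ABR}, or the constant map if $\mc{Q}_G=\{G\}$. That theorem shows that $\Psi$ is constant on every simplex, and so is any map factoring through it.

Conversely, a continuous image of $\partial(G,\s)$ in a Hausdorff space is compact, so its points are separated by real-valued continuous functions. It thus suffices to show that a continuous $f\colon\partial(G,\s)\to\mathbb{R}$ that is constant on simplices is constant on the limit set of each coset $gQ$ with $Q\in\mc{Q}_G$.

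Extend $f$ continuously over $G$ by Tietze's theorem. Let $\bG$ be the closure of the image of
\[
G\to(G\cup\{\infty\})\times\mathbb{R}^G,\qquad g\mapsto\big(g,(f(kg))_{k\in G}\big),
\]
where $G\cup\{\infty\}$ is the one-point compactification. This is a compactification in the sense of Section \ref{sec:visible}, and $f|_G$ extends continuously to it. Lemma \ref{lem:function} applies to each of the functions $g\mapsto f(kg)$, so $\bG$ is visible by Lemma \ref{lem:test}.

Theorem \ref{thm:main} gives a peripheral structure $\mc{P}$ whose members each have one limit point in $\bG$. The same then holds for all cosets of their conjugates. By Theorem \ref{thm:canonical}, each $gQ$ lies in such a coset. Thus $f$ has a limit at infinity along $gQ$, and so it is constant on the limit set of $gQ$ in $\partial(G,\s)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:criterion}]
The compact metrizable space $\partial_B(G,\mc{Q}_G)$ has more than one point exactly when $\mc{Q}_G\neq\{G\}$. By Theorem \ref{thm:canonical}, this happens exactly when $G$ is hyperbolic relative to a collection of proper subgroups. Now apply Theorem \ref{thm:boundary}.
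\end{proof}

\end{document}
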